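\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\h}{\mathfrak h}
\newcommand{\ca}{\mathcal}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arccosh}{arccosh}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title{Bethe states, invariant tori and long-time dynamics\\ in the classical limit of the Quantum Nonlinear Schr\"odinger Model}
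\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the classical limit of the repulsive quantum nonlinear Schr\"odinger model on a circle, with $N$ particles and coupling of order $1/N$. The Bethe states converge, with all their reduced density matrices, to the Haar measures on the invariant tori of the classical equation, and the rescaled Bethe quantum numbers become the action variables. Every torus arises, including those of infinite dimension. We then follow a condensate with an arbitrary profile of finite energy. It obeys the classical equation as long as $t=o(\sqrt N)$, spreads over its torus according to an explicit Gaussian law when $t$ is of order $\sqrt N$, and is equidistributed on the torus at most later times.
\end{abstract}

\section{Introduction}

The quantum nonlinear Schr\"odinger (QNLS) model of Lieb and Liniger \cite{LL} consists of $N$ bosons on the circle $\T=\R/\Z$ with Hamiltonian
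\[ H=-\sum_{j=1}^N\partial_j^2+2\gamma\sum_{1\le j<k\le N}\delta(x_j-x_k),\qquad \gamma>0. \]
It quantizes the defocusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls} \ii\partial_tu=-\partial_x^2u+2|u|^2u, \end{equation}
with $\gamma$ in the role of Planck's constant. Both systems are solved. The inverse scattering method decomposes the classical phase space into invariant tori $\ca T_I$, labelled by actions $I=(I_k)_{k\in\Z}$. The Bethe ansatz and the quantum inverse scattering method (QISM) give an eigenbasis $\Psi_n$, labelled by integers $n=(n_k)_{k\in\Z}$. The QISM was designed as the quantization of the classical method, so one expects $\Psi_n$ to be the quantum counterpart of the torus with $I=\gamma n$. We prove this and work out what it implies for the time evolution. Our starting point is the expansion of the monodromy matrix into explicit integral operators, which goes back to \cite{Sk,Gu} and was rederived by Vlaar \cite{Vl} from the degenerate affine Hecke algebra.

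Fix the mass $M>0$ and let $\gamma=M/N$. Our first main result, Thm.~\ref{thm:bethe}, says that if $\gamma n\to I$ in $\ell^1$, then all correlation functions of $\Psi_n$ converge to averages over $\ca T_I$. Moreover, form factors between neighbouring Bethe states converge in modulus to Fourier coefficients on $\ca T_I$. No smallness, finite-gap or non-resonance condition is needed, and these are the only limits of Bethe states with bounded energy per particle.

The second main result, Thm.~\ref{thm:dyn}, concerns $\e^{-\ii tH}(u/\sqrt M)^{\otimes N}$ for any $u\in H^1(\T)$ of mass $M$. The mean-field equation \eqref{nls} describes this state for $t=o(\sqrt N)$. Unless $\ca T_{I(u)}$ is a single circle of phases, it fails at $t\asymp\sqrt N$, where the angles on the torus acquire explicit Gaussian fluctuations. On any much longer time interval the state is, most of the time, close to the Haar measure on $\ca T_{I(u)}$.

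The correspondence has a long history in physics. Quantum and semiclassical spectra were compared by Kulish, Manakov and Faddeev \cite{KMF}, and Gaudin \cite{Ga} found the semicircle law for the Bethe roots of the ground state. The condensation of Bethe roots on the cuts of a finite-gap spectral curve, and the relation between form factors and averages over tori, have been developed at a formal level in \cite{Sm,KMMZ} and, for the QNLS model, by Bettelheim \cite{Be1,Be2}. Dephasing of condensates on the time scale $\sqrt N$ is also a familiar prediction, see e.g.\ \cite{CD}. Among rigorous results, the NLS hierarchy has been related to commuting energies of infinitely many bosons \cite{MNPRS}, and Moll \cite{Moll} proved Bohr--Sommerfeld conditions for the quantum Benjamin--Ono equation. The mean-field limit with $\delta$-interaction was established on the line by Ammari and Breteaux \cite{AB} and by Rosenzweig \cite{Ro}, whose error bound grows exponentially in $t$ and so reaches times of order $\log N$. Longer times have been reached in $\R^3$ by using dispersion \cite{DL,NRS}, which is absent on the circle. We know of no earlier proof of either main result.

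\subsection{Outline}

Sect.~\ref{sec:2} recalls the solutions of the two models, and Sect.~\ref{sec:3} the symbol calculus that links them. In Sect.~\ref{sec:4} we locate the Bethe roots and compute level spacings up to $O(\gamma)$. In Sect.~\ref{sec:5} we show that the quantum numbers generate the classical torus action, which yields the limit of the Bethe states. The time evolution is treated in Sect.~\ref{sec:6}, and Sect.~\ref{sec:7} lists what remains open. The appendices contain an example, estimates on the integral operators, and a non-degeneracy property of the NLS frequencies.

\section{The two models and their solution methods}\label{sec:2}

Throughout, $\gamma=M/N$, and limits refer to $N\to\infty$, possibly along a subsequence. We identify $\T$ with $[-\frac12,\frac12]$ and write $\h=L^2(\T)$, with inner product linear in the second argument. The operator $H$ is defined by its quadratic form on the symmetric subspace $\ca H_N$ of $\h^{\otimes N}$.

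\subsection{The Bethe ansatz and the QISM}

Let $n=(n_k)_{k\in\Z}$ be nonnegative integers with sum $N$, and let $m_1\le\dots\le m_N$ be the list in which $k$ occurs $n_k$ times.

\begin{prop}[\cite{LL,YY,Do}]
The Bethe ansatz equations
\begin{equation}\label{bae} \lambda_j-2\sum_{i\ne j}\arctan\frac{\gamma}{\lambda_j-\lambda_i}=2\pi m_j,\qquad j=1,\dots,N, \end{equation}
have a unique solution $\lambda_1<\dots<\lambda_N$. The normalized Bethe wavefunctions $\Psi_n$ form an orthonormal basis of $\ca H_N$, and $H\Psi_n=E(n)\Psi_n$ with $E(n)=\sum_j\lambda_j^2$.
\end{prop}

We define $\hat n_k$ by $\hat n_k\Psi_n=n_k\Psi_n$. Multiplying \eqref{bae} by $m_j$ and summing gives
\begin{equation}\label{virial} E(n)=\sum_k(2\pi k)^2n_k+\sum_j(\lambda_j-2\pi m_j)^2+4\pi\sum_{i\ne j}(m_j-m_i)\arctan\frac{\gamma}{\lambda_j-\lambda_i}, \end{equation}
in which every term is nonnegative.

For $r\ge1$ let $\Sigma_r^+=\{x_1>y_1>\dots>x_r>y_r\}$ and $\Sigma_r^-=\{y_1>x_1>\dots>y_r>x_r\}$, inside $[-\frac12,\frac12]^{2r}$. Put $\Delta_0(\lambda)=2\cos(\lambda/2)$, and let $\Delta_r(\lambda)$ be the operator on $\h^{\otimes r}$ with kernel
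\begin{equation}\label{kernel} \bigl(\e^{-\ii\lambda/2}1_{\Sigma_r^+}+\e^{\ii\lambda/2}1_{\Sigma_r^-}\bigr)\,\e^{\ii\lambda\sum_j(x_j-y_j)}. \end{equation}
Its Hilbert--Schmidt norm is at most $2\e^{|\im\lambda|/2}/\sqrt{(2r)!}$. The transfer matrix, which is $a^+_\lambda+a^-_\lambda$ restricted to $\ca H_N$ in the notation of \cite[Sects.~5--6]{Vl}, is
\begin{equation}\label{transfer} T(\lambda)=\sum_{r\ge0}\gamma^r\sum_{\mathbf i}\Delta_r(\lambda)_{\mathbf i}. \end{equation}
Here $\mathbf i$ runs over the $r$-tuples of distinct particle labels, and the subscript indicates the variables acted on.

\begin{prop}[\cite{Sk,Gu,KBI}]
We have $T(\lambda)\Psi_n=\tau_n(\lambda)\Psi_n$, where $\tau_n$ is the entire function
\begin{equation}\label{tau} \tau_n(\lambda)=\e^{\ii\lambda/2}\prod_j\Bigl(1-\frac{\ii\gamma}{\lambda-\lambda_j}\Bigr)+\e^{-\ii\lambda/2}\prod_j\Bigl(1+\frac{\ii\gamma}{\lambda-\lambda_j}\Bigr). \end{equation}
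\end{prop}

\subsection{The classical inverse scattering method}

For $u\in\h$, the Picard series shows that
\[ \Delta(\lambda;u)=\sum_{r\ge0}\inner{u^{\otimes r}}{\Delta_r(\lambda)u^{\otimes r}} \]
is the trace of the monodromy of the Zakharov--Shabat system $f'=\bigl(\begin{smallmatrix}-\ii\lambda/2&\bar u\\ u&\ii\lambda/2\end{smallmatrix}\bigr)f$. We use the bracket $\{b,c\}=-\ii\int(\partial_ub\,\partial_{\bar u}c-\partial_{\bar u}b\,\partial_uc)\dd x$, and a dot denotes $\partial_\lambda$. The following facts are taken from \cite{GK}; see also \cite{Mol,Ko}. The spectral parameter of \cite{GK} is $-\lambda/2$, and the label $k$ is reversed accordingly.

\begin{itemize}
\item[(C1)] The zeros of $\Delta^2-4$, with multiplicity, are real numbers $\dots<\lambda_k^-\le\lambda_k^+<\lambda_{k+1}^-\le\dots$ with $\lambda_k^\pm-2\pi k\to0$ as $|k|\to\infty$. We have $(-1)^k\Delta\ge2$ on the \emph{gap} $g_k=[\lambda_k^-,\lambda_k^+]$, and $|\Delta|<2$ on the \emph{bands} between the gaps. The zeros of $\dot\Delta$ are simple, and there is exactly one, $\nu_k$, in each $g_k$. In horizontal strips $\Delta-2\cos(\lambda/2)\to0$ as $|\lambda|\to\infty$.
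\item[(C2)] Let $\rho=\pi^{-1}\arccosh|\Delta/2|$ on the gaps and $\rho=0$ elsewhere. Put
\[ G(\lambda)=\int\frac{\rho(\lambda')\dd\lambda'}{\lambda-\lambda'},\qquad p=\frac\lambda2-G. \]
Then $\Delta=2\cos p$ and $\re p=\pi k$ on $g_k$, and $p$ increases on the bands. The \emph{actions} $I_k=\int_{g_k}\rho$ satisfy $\sum_kI_k=\|u\|^2$. If finitely many of them are nonzero, then $\int\lambda^2\rho=\int(|u'|^2+|u|^4)$.
\item[(C3)] There is a real analytic diffeomorphism $z:\h\to\ell^2(\Z)$ with $|z_k|^2=I_k$, $\{z_j,\bar z_k\}=-\ii\delta_{jk}$ and $\{z_j,z_k\}=0$. The sets on which $\Delta(\cdot\,;u)$ is a given function are the compact tori $\ca T_I=\{u:I(u)=I\}$, $I\in\ell^1_+$. We have $u\in H^1$ if and only if $\sum k^2I_k<\infty$. On $H^1$ the energy $\int(|u'|^2+|u|^4)$ is an analytic function $h(I)$ of the actions, and \eqref{nls} reads $z_k(t)=\e^{-\ii t\omega_k}z_k(0)$ with $\omega_k=\partial h/\partial I_k$.
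\end{itemize}

We write $\Delta_I,\rho_I,G_I,p_I$ for the objects attached to $\ca T_I$. The compact group $\Theta=(\R/2\pi\Z)^\Z$ acts on $\h$ by $R_\theta:z_k\mapsto\e^{-\ii\theta_k}z_k$. For finitely supported $\theta$ this is the time-one flow of $\theta\cdot I$, and constant sequences act by the \emph{phases} $u\mapsto\e^{-\ii\alpha}u$. Let $\mu_I$ be the invariant probability measure on $\ca T_I$.

Let $S=\{k:I_k>0\}$ be the set of open gaps, and let $\Lambda$ be the set of finitely supported $l\in\Z^S$ with $\sum_kl_k=0$. The characters $\chi_l=\prod_k(z_k/\sqrt{I_k})^{l_k}$, $l\in\Lambda$, satisfy $\chi_l\circ R_\theta=\e^{-\ii l\cdot\theta}\chi_l$. They span a dense subspace of the phase-invariant continuous functions on $\ca T_I$.

\section{Symbols and limit measures}\label{sec:3}

We use the standard Wick calculus, cf.\ \cite{AN}. Let $\ca W$ be the space of functions $b(u)=\sum_r\inner{u^{\otimes r}}{b_ru^{\otimes r}}$, where the $b_r$ are bounded operators on $\h^{\otimes r}$ and $\sum_rR^r\|b_r\|<\infty$ for all $R$. Put
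\[ \hat b=\sum_r\gamma^r\sum_{\mathbf i}(b_r)_{\mathbf i}\quad\text{on }\ca H_N,\qquad\text{so that}\quad\|\hat b\|\le\sum_rM^r\|b_r\|. \]
This operator depends only on the function $b$, and its adjoint has symbol $\bar b$. By \eqref{transfer}, \emph{$T(\lambda)$ has symbol $\Delta(\lambda;\cdot)$}. These symbols are bounded in $\ca W$ when $\lambda$ ranges over a horizontal strip.

For $\|v\|^2=M$ let $\Phi_v=(v/\sqrt M)^{\otimes N}$. Write $\nabla=\partial_{\bar u}$, and let $\nabla^\perp b(v)$ be the component of $\nabla b(v)$ orthogonal to $v$. Part (iii) below is a central limit theorem for quantum $U$-statistics, cf.\ \cite{GB}.

\begin{lem}\label{lem:wick}
Let $b,c\in\ca W$. The first two statements hold uniformly on bounded sets of symbols, and uniformly in $v$.
\begin{itemize}
\item[(i)] In norm, $\hat b\hat c=\widehat{bc}+O(\gamma)$ and $[\hat b,\hat c]=\ii\gamma\widehat{\{b,c\}}+O(\gamma^2)$.
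\item[(ii)] $\|(\hat b-b(v))\Phi_v\|=\sqrt\gamma\,\|\nabla^\perp b(v)\|+O(\gamma)$.
\item[(iii)] If $b$ is real, the distribution of $\gamma^{-1/2}(\hat b-b(u))$ in the state $\Phi_u$ tends to the centred Gaussian with variance $\|\nabla^\perp b(u)\|^2$.
\end{itemize}
\end{lem}

\begin{proof}
(i) In the product of terms of orders $r,r'\le N$, sort the pairs of tuples by their number $j$ of common labels. The pairs with $j=0$ produce $\widehat{bc}$, and those with $j=1$ produce $\gamma$ times the operator with symbol $\int\partial_ub\,\partial_{\bar u}c$. At most $\binom rj{r'}^jN^{r+r'-j}$ pairs have $j$ common labels. Hence those with $j\ge j_0$ contribute at most $(r'/N)^{j_0}2^rM^{r+r'}\|b_r\|\|c_{r'}\|$.

(ii) Split each tensor factor as $\C v\oplus v^\perp$. The part of $\hat b_r\Phi_v$ with $j$ factors in $v^\perp$ is a sum of $\binom Nj$ orthogonal vectors, each of norm at most $M^r(r/N)^j\|b_r\|$. As $j\le r\le N$, the parts with $j\ge2$ add up to $O(C^r\|b_r\|/N)$. After summing over $r$, and up to $O(\gamma)$, the part with $j=0$ is $b(v)\Phi_v$. The part with $j=1$ is the sum of the $N$ vectors obtained by replacing one factor of $\Phi_v$ with $\sqrt MN^{-1}\nabla^\perp b(v)$.

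(iii) Since $\inner u{\nabla b(u)}$ is real, there is a bounded self-adjoint $o$ with $ou=\nabla b(u)$. Let $c(v)=\inner v{ov}$. Then $f=b-c-b(u)+c(u)$ vanishes to second order at $u$. For bounded $s$ we have $\e^{\ii s\hat c/\sqrt\gamma}\Phi_u=\Phi_v$ with $v=u+O(\sqrt\gamma)$, so $\|\hat f\Phi_v\|=O(\gamma)$ by (ii). By Duhamel's formula the characteristic functions for $b$ and $c$ differ by $O(\sqrt\gamma)$. Finally, $\hat c=\gamma\sum_jo_j$ is a sum of independent identically distributed variables.
\end{proof}

Let $\Gamma^{(r)}[\Phi]$ be the $r$-particle reduced density matrix of a unit vector $\Phi\in\ca H_N$. For $v\in\h$ put $\Gamma^{(r)}[v]=M^{-r}|v^{\otimes r}\rangle\langle v^{\otimes r}|$, and for a measure $\mu$ put $\Gamma^{(r)}[\mu]=\int\Gamma^{(r)}[v]\dd\mu(v)$.

\begin{prop}[Weak quantum de Finetti theorem \cite{AN,LNR}]
Every sequence of unit vectors $\Phi_N\in\ca H_N$ has a subsequence along which $\Gamma^{(r)}[\Phi_N]\to\Gamma^{(r)}[\mu]$ weakly-$*$ for all $r$. Here $\mu$ is a unique phase-invariant probability measure on $\{\|v\|^2\le M\}$. If $\mu$ is carried by the sphere $\|v\|^2=M$, the convergence holds in trace norm.
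\end{prop}

We call $\mu$ the \emph{limit measure}. It satisfies $\inner{\Phi_N}{\hat b\Phi_N}\to\int b\dd\mu$ if all $b_r$ are compact. When $\mu$ is carried by the sphere, this holds for all $b\in\ca W$, uniformly on bounded sets.

\section{The Bethe roots in the classical limit}\label{sec:4}

From now on fix $I\in\ell^1_+$ with $\sum_kI_k=M$. Gaps and bands are those of $I$ unless stated otherwise. For a Bethe state define
\[ \rho_n=\gamma\sum_j\delta_{\lambda_j},\qquad G_n(\lambda)=\sum_j\frac\gamma{\lambda-\lambda_j},\qquad G_n^\pm(\lambda)=\int_0^1G_n(\lambda\pm\ii s\gamma)\dd s. \]
At distance greater than $\gamma$ from the roots, \eqref{tau} becomes
\begin{equation}\label{loop} \tau_n=\e^{\ii(\lambda/2-G_n^-)}+\e^{-\ii(\lambda/2-G_n^+)}. \end{equation}

\subsection{Location of the roots}

\begin{prop}\label{prop:roots}
For a sequence of Bethe states, $\gamma n\to I$ in $\ell^1$ if and only if $\tau_n\to\Delta_I$ pointwise on $\R$. In that case $\tau_n\to\Delta_I$ uniformly on horizontal strips, $\rho_n\to\rho_I$ weakly, and $\max_j\dist(\lambda_j,g_{m_j})\to0$.
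\end{prop}

\begin{proof}
For real $\lambda$ other than a root,
\[ \tau_n(\lambda)=2\cos\phi(\lambda)\prod_j\sqrt{1+\frac{\gamma^2}{(\lambda-\lambda_j)^2}},\qquad\phi(\lambda)=\frac\lambda2-\sum_j\arctan\frac\gamma{\lambda-\lambda_j}. \]
The function $\phi$ increases between consecutive roots. By \eqref{bae} we have $\phi(\lambda_j\pm0)=\pi m_j\mp\frac\pi2$, and also $\dot\phi(\lambda_j\pm0)>1/\gamma$. Together with $m_1\le\dots\le m_N$, this gives
\begin{equation}\label{label} |\tau_n(\lambda_j)|>2,\qquad \pi m_j<\phi(\lambda)+\tfrac\pi2\ \text{ if }\lambda_j<\lambda,\qquad\pi m_j>\phi(\lambda)-\tfrac\pi2\ \text{ if }\lambda_j>\lambda. \end{equation}

The $\tau_n$ are uniformly bounded on strips, because $\|T(\lambda)\|$ is. From any subsequence we can therefore extract one along which $\tau_n\to\tau$ locally uniformly, $\rho_n\to\rho$ vaguely, and $\Psi_n$ has a limit measure $\mu$. The symbol $|\Delta(\lambda;\cdot)-\tau(\lambda)|^2$ has compact kernels, so Lemma~\ref{lem:wick}(i) gives
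\begin{equation}\label{support} \int|\Delta(\lambda;v)-\tau(\lambda)|^2\dd\mu(v)=\lim\|(T(\lambda)-\tau(\lambda))\Psi_n\|^2=0. \end{equation}
Taking countably many $\lambda$ and using (C3), we see that $\mu$ is carried by a single torus $\ca T_J$ and that $\tau=\Delta_J$. Let $G$ be the Cauchy transform of $\rho$. By \eqref{loop}, $\cos(\lambda/2-G)=\cos(\lambda/2-G_J)$ for $\im\lambda>0$. Both transforms vanish at $\ii\infty$, so $G=G_J$ and $\rho=\rho_J$.

In the band of $J$ to the right of its $k$-th gap, choose $\alpha_k<\beta_k$ at which $p_J$ equals $\pi k+\frac\pi4$ and $\pi k+\frac{3\pi}4$. By \eqref{label}, a neighbourhood of $[\alpha_k,\beta_k]$ is eventually free of roots. Hence $\phi\to p_J$ at $\alpha_k$ and $\beta_k$. By \eqref{label} again, the roots to the left of $\alpha_k$ have $m_j\le k$, and those to the right of $\beta_k$ have $m_j\ge k+1$. So the roots with $m_j=k$ are those in $(\beta_{k-1},\alpha_k)$, and $\gamma n_k\to J_k$ for every $k$. Either hypothesis of the proposition forces $J=I$. Since $\sum\gamma n_k=\sum I_k$, termwise convergence implies convergence in $\ell^1$. This proves the equivalence.

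When $J=I$ no mass is lost. Thus $\rho_n\to\rho_I$ weakly and $\mu$ is carried by the sphere, so that $\tau_n(\lambda)=\inner{\Psi_n}{T(\lambda)\Psi_n}$ converges uniformly on strips. By (C1), $|\Delta_I|$ is bounded away from $2$ at real points a fixed distance from the gaps. So \eqref{label} places all roots within $o(1)$ of the union of the gaps. The points $\alpha_k,\beta_k$ stay a fixed distance from the gaps, because $\Delta_I$ is Lipschitz on $\R$ and equals $\pm\sqrt2$ there. Hence $\phi-p_I\to0$ at these points uniformly in $k$, and the labelling above holds for all $k$ at once.
\end{proof}

Given $\delta_N\to0$, let $\ca N=\{n:\|\gamma n-I\|_1\le\delta_N\}$, and let $P$ be the projection onto the span of the $\Psi_n$ with $n\in\ca N$. The sequence $\delta_N$ is arbitrary, so limits as in Prop.~\ref{prop:roots} are uniform on $\ca N$.

\begin{defn}
A bounded sequence $\Phi_N\in\ca H_N$ is \emph{concentrated at $I$} if $\|(1-P)\Phi_N\|\to0$ for some choice of $\delta_N\to0$.
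\end{defn}

\begin{cor}\label{cor:conc}
A bounded sequence $\Phi_N$ is concentrated at $I$ if and only if $(T(\lambda)-\Delta_I(\lambda))\Phi_N\to0$ for all real $\lambda$. In that case $\hat b\Phi_N$ is concentrated at $I$ for $b\in\ca W$, and for unit vectors every limit measure is carried by $\ca T_I$. For $u\in\ca T_I$ the states $\Phi_u$ are concentrated at $I$.
\end{cor}

\begin{proof}
Necessity follows from Prop.~\ref{prop:roots}. For sufficiency fix $\delta>0$. There are $\eta>0$ and finitely many real points such that, for large $N$, the bound $|\tau_n-\Delta_I|<\eta$ at these points implies $\|\gamma n-I\|_1\le\delta$. Otherwise a diagonal sequence and Vitali's theorem would contradict Prop.~\ref{prop:roots}. Now apply Chebyshev's inequality. The other claims follow from Lemma~\ref{lem:wick}(i),(ii) and the argument of \eqref{support}.
\end{proof}

\subsection{An implicit equation for the root distribution}

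We now use the fact that \eqref{loop} is entire as an equation for $G_n$. Nekrasov's equations play a similar role for discrete $\beta$-ensembles \cite{BGG}.

Let $d>0$ be the infimum of the band lengths, and fix $0<\eps<\min(1,d/4)$. Let $\D_k$ be the disc about the midpoint $c_k$ of $g_k$ with radius $\varrho_k=|g_k|/2+\eps$. Write $\oint_k$ for $\frac1{2\pi\ii}\oint_{\partial\D_k}\mathrm d\lambda$. Let $\ca A_k$ be the Banach algebra of series $\sum_{j\in\Z}a_j((\lambda-c_k)/\varrho_k)^j$ with norm $\sum|a_j|$, and let $\Pi_k$ be the projection onto the terms with $j<0$.

Let $X=X_\eps$ be the Banach space of sums $F=\sum_kF_k$ with $F_k\in\Pi_k\ca A_k$ and $\|F\|=\sum\|F_k\|<\infty$. Its elements are holomorphic outside the discs. Put $\res F=(\oint_kF)_k\in\ell^1$. For $j\ne k$, Cauchy's estimates give $\|F_j\|_{\ca A_k}\le C\|F_j\|/|j-k|$. Hence, with $F_k^{\rm ext}=F-F_k$,
\begin{equation}\label{ext} \Pi_kF_k^{\rm ext}=0,\qquad\sum_k\|F\|_{\ca A_k}^2\le C\|F\|^2. \end{equation}
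Define
\[ \mathfrak T(F,F')=\sum_k\Pi_k\bigl[\e^{\ii(\lambda/2-F)}+\e^{-\ii(\lambda/2-F')}\bigr],\qquad\mathfrak F(F)=\mathfrak T(F,F). \]
Since $\Pi_k[\e^{\pm\ii\lambda/2}(F_k^{\rm ext})^j]=0$, we have $\|\Pi_k[\e^{\pm\ii\lambda/2}F^j]\|\le C^j\|F_k\|\|F\|^{j-1}$. So $\mathfrak T:X\times X\to X$ is analytic and bounded on bounded sets. By (C2), $G_I\in X$, $\mathfrak F(G_I)=0$ and $\res G_I=I$.

\begin{lem}\label{lem:ift}
The map $(\mathfrak F,\res):X\to X\times\ell^1$ has an analytic inverse $\mathbf K$ near $G_I$.
\end{lem}

\begin{proof}
Write $p=p_I$. The derivative at $G_I$ is $\mathfrak LF=(\sum_k\Pi_k[2F\sin p],\res F)$, and we must show that it is bijective. Let $\varsigma_k=(1-|g_k|^2/4(\lambda-c_k)^2)^{1/2}$, with $\varsigma_k(\infty)=1$. By (C1),
\[ 2\sin p=\psi_k\,(\lambda-c_k)\,\varsigma_k, \]
where $\psi_k$ is holomorphic and has no zeros on the disc of radius $\varrho_k+\eps$. The norms of $\psi_k^{\pm1}$ and $\varsigma_k^{\pm1}$ in $\ca A_k$ are bounded in $k$; for $\psi_k^{\pm1}$ use the asymptotics in (C1) and the maximum principle. The equations $\Pi_k[2F_k\sin p]=Y_k$ and $\oint_kF_k=a_k$ have the unique solution
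\[ F_k=\frac{a_k+\Pi_k[\psi_k^{-1}Y_k]}{(\lambda-c_k)\varsigma_k}. \]
So the block diagonal part of $\mathfrak L$ is invertible. The remaining part has components
\[ \Pi_k[2F_k^{\rm ext}\sin p]=\Pi_k\bigl[2F_k^{\rm ext}\bigl(\sin p-\sin(\lambda/2-G_{I,k}^{\rm ext})\bigr)\bigr]. \]
Each is compact by Montel's theorem, and has norm at most $CI_k\|F\|$. Thus $\mathfrak L$ is Fredholm of index zero.

Suppose $\mathfrak LF=0$. By symmetry we may assume $F(\bar\lambda)=\overline{F(\lambda)}$. The function $(\lambda-c_k)\varsigma_kF$ continues holomorphically into $\D_k$. So $F$ continues to the complement of the gaps, and it is regular at the closed gaps since $\res F=0$. On an open gap its boundary values are integrable, imaginary and opposite to each other. Therefore $U=\re\int^\lambda F$ is single-valued and continuous on $\C$, harmonic off the open gaps, and constant on each of them. Integrating each $F_k=O(\lambda^{-2})$ from infinity, we may assume that $U\to0$ on the circles $|\lambda|=(2K+1)\pi$ as $K\to\infty$.

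If $U\not\equiv0$, then $U$ or $-U$ attains its maximum over a large disc on an open gap $g_k$. Then the normal derivative $-\im F(x+\ii0)$ has one sign on $g_k$. Its integral is $\pi\oint_kF=0$, so $F$ vanishes on $g_k$, and hence identically. This is a contradiction, so $F=0$.
\end{proof}

Put $\mathbf G(J)=\mathbf K(0,J)$, for $J$ in a ball about $I$ in $\ell^1$. Then
\begin{equation}\label{GJ} \mathbf G(J)=G_J\qquad\text{for }J\in\ell^1_+\text{ near }I. \end{equation}
Indeed, by (C3) and \eqref{kernel}, $\Delta_J\to\Delta_I$ uniformly on strips as $J\to I$. By Rouch\'e's theorem the gaps of $J$ are then uniformly close to those of $I$. So $G_{J,k}\to G_{I,k}$ for each $k$, with $\|G_{J,k}\|\le CJ_k$. Hence $G_J\to G_I$ in $X$, and $\mathfrak F(G_J)=0$ gives \eqref{GJ}.

\subsection{Level spacings}

Consider the bounded quadratic polynomial on $X$
\[ \mathfrak E(F)=\sum_k\oint_k(\lambda-2\pi k)^2F_k+4\pi\sum_{k\ne k'}(k-k')\oint_k\oint_{k'}\frac{F_k(\lambda)F_{k'}(\lambda')}{\lambda-\lambda'}. \]
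For finitely supported $J\in\ell^1_+$ near $I$, integrate the identity $\re p_J=\pi k$ against $\rho_J$ over the $k$-th gap. This gives the classical form of \eqref{virial},
\begin{equation}\label{energy} h(J)=\int\lambda^2\rho_J=\sum_k(2\pi k)^2J_k+\mathfrak E(\mathbf G(J)). \end{equation}
By density, the NLS frequencies are therefore $\omega_k=(2\pi k)^2+\partial_k(\mathfrak E\circ\mathbf G)$. This formula extends $\omega_k$ analytically to a ball about $I$ in $\ell^1$.

\begin{prop}\label{prop:spacing}
Let $l\in\Lambda$. Uniformly for $n\in\ca N$,
\[ \Omega_l(n):=E(n)-E(n-l)=l\cdot\omega(\gamma n)+O(\gamma). \]
\end{prop}

\begin{proof}
By Prop.~\ref{prop:roots}, the roots with $m_j=k$ lie within $o(1)$ of $g_k$. So $\|G_{n,k}\|\le C\gamma n_k$, $\res G_n=\gamma n$, and $G_n\to G_I$ in $X_\eps$ for every admissible $\eps$. The map $F\mapsto F^\pm-F$, with $F^\pm$ defined like $G_n^\pm$, has norm $O(\gamma)$ from $X_{\eps/2}$ to $X_\eps$. Since $\tau_n$ is entire, $\mathfrak T(G_n^-,G_n^+)=0$. Hence
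\[ \mathfrak F(G_n)=\mathfrak T(G_n,G_n)-\mathfrak T(G_n^-,G_n^+)=O(\gamma),\qquad G_n=\mathbf K(\mathfrak F(G_n),\gamma n)=\mathbf G(\gamma n)+O(\gamma). \]
The same holds for $n'=n-l$, whose entries are nonnegative for large $N$, and with $\eps/2$ in place of $\eps$. So $G_n-G_{n'}=O(\gamma)$ in $X_{\eps/2}$, and
\[ (G_n^\pm-G_n)-(G_{n'}^\pm-G_{n'})=O(\gamma^2)\quad\text{in }X_\eps. \]
The second derivative of $\mathfrak T$ is bounded on bounded sets, so $\mathfrak F(G_n)-\mathfrak F(G_{n'})=O(\gamma^2)$. Applying $\mathbf K$,
\begin{equation}\label{dG} G_n-G_{n'}=\gamma\,D\mathbf G(\gamma n)\,l+O(\gamma^2). \end{equation}
In \eqref{virial} we have $|\lambda_j-\lambda_i|\ge c|m_j-m_i|$ for some $c>0$. Replacing each arctangent by its argument therefore gives
\[ \gamma E(n)=\gamma\sum_k(2\pi k)^2n_k+\mathfrak E(G_n)+O(\gamma^2). \]
Subtract the same formula for $n'$, use \eqref{dG}, and divide by $\gamma$.
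\end{proof}

\section{Bethe states and invariant tori}\label{sec:5}

\subsection{The quantum numbers as actions}

On the circles $\partial\D_k$ the function $\sin p_I$ is bounded above and away from zero, uniformly in $k$. So for $\lambda\in\partial\D_k$ the map $G\mapsto2\cos(\lambda/2-G)$ has an inverse $f_\lambda$ on a disc of fixed radius about $\Delta_I(\lambda)$:
\[ f_\lambda(w)=G_I(\lambda)+\frac{w-\Delta_I(\lambda)}{2\sin p_I(\lambda)}+\sum_{j\ge2}a_j(\lambda)(w-\Delta_I(\lambda))^j,\qquad|a_j|\le C^j. \]
Near $\ca T_I$ we have $I_k(v)=\oint_kf_\lambda(\Delta(\lambda;v))$. The \emph{linearized actions}
\[ \iota_k=\oint_k\frac{\Delta(\lambda;\cdot)}{2\sin p_I(\lambda)} \]
are real, are bounded in $\ca W$, and satisfy $\mathrm d\iota_k=\mathrm dI_k$ at every point of $\ca T_I$. The operators $\hat\iota_k$ are diagonal in the Bethe basis.

\begin{lem}\label{lem:bs}
Uniformly for $n\in\ca N$, we have $\sum_k\sup_{\partial\D_k}|\tau_n-\Delta_I|^2\to0$ and
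\[ \gamma n_k=\oint_kf_\lambda(\tau_n(\lambda))+\gamma q_k(n), \]
where $q(n)$ converges in $\ell^1$ to a sequence $q$ that depends only on $I$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{loop} and \eqref{ext}, since $G_n^\pm\to G_I$ in $X$. Let $\kappa_k=\sum_j\gamma n_j(1+|k-j|)^{-2}$. This sequence converges in $\ell^1$, and near $\partial\D_k$ we have $|\dot G_n|+|\ddot G_n|\le C\kappa_k$. Expanding \eqref{loop} on $\partial\D_k$ gives
\[ \tau_n=(2-\gamma\dot G_n)\cos(\lambda/2-G_n)+O(\gamma^2\kappa_k), \]
and hence $G_n-f_\lambda(\tau_n)=\frac\gamma2\dot G_n\cot(\lambda/2-G_n)+O(\gamma^2\kappa_k)$. So each $q_k(n)$ converges and $|q_k(n)|\le C\kappa_k$. Convergence in $\ell^1$ follows by domination.
\end{proof}

Let $u_m=\inner{\e^{2\pi\ii mx}}u$. A \emph{monomial} $B$ is a fixed finite product of operators with symbols $\bar u_mu_{m'}$, and $b$ denotes the product of these symbols. By Lemma~\ref{lem:wick}(i) and the Leibniz rule, $B=\hat b+O(\gamma)$ and $[\hat c,B]=\ii\gamma\widehat{\{c,b\}}+O(\gamma^2)$ for $c\in\ca W$. By the Stone--Weierstrass theorem, the functions $b$ span a dense subspace of the phase-invariant continuous functions on $\ca T_I$.

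\begin{lem}\label{lem:comm}
Let $B$ be a monomial. Uniformly over all finitely supported $\theta$ with $|\theta_k|\le\pi$,
\[ \Bigl\|P\Bigl[\theta\cdot\hat n-\gamma^{-1}\sum_k\theta_k\hat\iota_k,\;B\Bigr]P\Bigr\|\to0. \]
\end{lem}

\begin{proof}
Let $Y(\lambda)=(T(\lambda)-\Delta_I(\lambda))P$. By Lemma~\ref{lem:bs}, on the range of $P$ the first entry of the commutator equals a scalar plus
\[ \theta\cdot(q(\hat n)-q)+\gamma^{-1}\sum_{j\ge2}\sum_k\theta_k\oint_ka_jY^j. \]
The first term tends to zero in norm. For the second, parametrize all the circles by a common angle. At a fixed angle write $Y_k$ for the value of $Y$ on $\partial\D_k$, and let $Z_k=[Y_k,PBP]=P[T,B]P$. The $Y_k$ are diagonal, so $\eta^2:=\sup\|\sum_kY_kY_k^*\|\to0$ by Lemma~\ref{lem:bs}, the supremum being over the angle. By Lemma~\ref{lem:tail}(i), $\sum_k\|Z_k\|^2\le C\gamma^2$.

Now $[Y_k^j,PBP]=\sum_{a=0}^{j-1}Y_k^aZ_kY_k^{j-1-a}$, and for $j\ge2$ every term begins or ends with a factor $Y_k$. We use the inequality $\|\sum_kY_kW_k\|\le\|\sum_kY_kY_k^*\|^{1/2}(\sum_k\|W_k\|^2)^{1/2}$ and its adjoint. They bound the commutator of the second term with $PBP$ by $\sum_{j\ge2}jC^j\eta^{j-1}$, which tends to zero.
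\end{proof}

\subsection{The quantum torus action}

For $\theta\in\Theta$ let $U_\theta=\e^{-\ii\theta\cdot\hat n}$. This is a strongly continuous representation of $\Theta$ on $\ca H_N$, and it commutes with $H$ and $P$. The next result is an Egorov theorem for this representation. We shall need it for $\theta$ of infinite support.

\begin{thm}\label{thm:egorov}
Let $\theta\in\Theta$, and let $\Phi_N$ be unit vectors concentrated at $I$ with limit measure $\mu$. Then $U_\theta\Phi_N$ has limit measure $(R_\theta)_*\mu$. Consequently, for $b,c\in\ca W$,
\begin{equation}\label{egorov} \limsup\|P(U_\theta^*\hat bU_\theta-\hat c)P\|\le2\sup_{\ca T_I}|b\circ R_\theta-c|. \end{equation}
\end{thm}

\begin{proof}
We may assume $\Phi_N=P\Phi_N$ and $|\theta_k|\le\pi$. First let $\theta$ be finitely supported, and put $\Phi^s=U_{s\theta}\Phi_N$ for $s\in[0,1]$. By Lemma~\ref{lem:comm}, for every monomial $B$,
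\[ \frac{\mathrm d}{\mathrm ds}\inner{\Phi^s}{B\Phi^s}=\inner{\Phi^s}{\widehat{\{b,\theta\cdot\iota\}}\Phi^s}+o(1), \]
uniformly in $s$. By the Arzel\`a--Ascoli theorem, every subsequence has a further one along which all the functions $\inner{\Phi^s}{B\Phi^s}$ converge. By Cor.~\ref{cor:conc}, each $\Phi^s$ then has a limit measure $\mu_s$ on $\ca T_I$. Since $\mathrm d\iota_k=\mathrm dI_k$ there,
\begin{equation}\label{liouville} \int b\dd\mu_s-\int b\dd\mu_0=\int_0^s\!\!\int\{b,\theta\cdot I\}\dd\mu_{s'}\dd s'. \end{equation}

This identity extends to every smooth phase-invariant function $b$ on $\h$. To see this, first compose $b$ with the projection onto the Fourier modes $|m|\le K$. As $K\to\infty$, both $b$ and its derivative along the vector field of $\theta\cdot I$ are approximated uniformly on $\ca T_I$, because this field is continuous and $\ca T_I$ is compact. Then approximate in $C^1$ by polynomials in these finitely many modes, and average over phases. In particular \eqref{liouville} holds for $\chi_l$, which is the restriction of a monomial in the $z_k,\bar z_k$. We obtain $\int\chi_l\dd\mu_s=\e^{-\ii sl\cdot\theta}\int\chi_l\dd\mu$ for all $l\in\Lambda$, that is, $\mu_s=(R_{s\theta})_*\mu$.

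For general $\theta$ write $\theta=\theta'+\theta''$, where $\theta'$ is the part with $|k|\le K$. Apply Lemmas~\ref{lem:comm} and \ref{lem:tail}(ii) to the finite truncations of $\theta''$, and pass to the strong limit. This gives $\|P[\theta''\cdot\hat n,B]P\|\le CK^{-1/2}+o(1)$. So the expectations of $B$ in $U_\theta\Phi_N$ and in $U_{\theta'}\Phi_N$ differ by at most $CK^{-1/2}+o(1)$. As $K\to\infty$ we have $R_{\theta'}\to R_\theta$ uniformly on $\ca T_I$, and the first claim follows.

Finally, any sequence of unit vectors in the range of $P$ is concentrated at $I$. So the numerical radius of the operator in \eqref{egorov} has upper limit at most $\sup_{\ca T_I}|b\circ R_\theta-c|$. The norm is at most twice the numerical radius.
\end{proof}

\subsection{The limit of the Bethe states}

\begin{thm}[Bethe states quantize the invariant tori]\label{thm:bethe}
Let $I\in\ell^1_+$ have sum $M$, and suppose $\gamma n\to I$ in $\ell^1$. Then for all $r\ge1$, $b\in\ca W$ and $l\in\Lambda$:
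\begin{itemize}
\item[(a)] $\Gamma^{(r)}[\Psi_n]\to\Gamma^{(r)}[\mu_I]$ in trace norm;
\item[(b)] $|\inner{\Psi_{n-l}}{\hat b\Psi_n}|\to|\int b\,\bar\chi_l\dd\mu_I|$;
\item[(c)] $E(n)-E(n-l)\to l\cdot\omega(I)$.
\end{itemize}
Conversely, any sequence of Bethe states with $E(n)=O(N)$ has a subsequence with $\gamma n\to I$ for some $I$, and then $\ca T_I\subset H^1$.
\end{thm}

\begin{proof}
(a) The operator $U_\theta$ multiplies $\Psi_n$ by a phase. By Thm.~\ref{thm:egorov}, every limit measure is a $\Theta$-invariant probability measure on $\ca T_I$, so it equals $\mu_I$.

(b) Both $\Psi_n$ and $\hat b\Psi_n$ are concentrated at $I$. Apply \eqref{egorov} with symbols $c$ that approximate $b\circ R_\theta$ on $\ca T_I$, and then use (a). For each $\theta$ this gives
\[ \sum_{n'}|\inner{\Psi_{n'}}{\hat b\Psi_n}|^2\e^{\ii\theta\cdot(n'-n)}=\inner{\hat b\Psi_n}{U_\theta^*\hat bU_\theta\Psi_n}\longrightarrow\int\bar b\;(b\circ R_\theta)\dd\mu_I. \]
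Multiply by $\e^{\ii l\cdot\theta}$ and integrate over $\Theta$, using dominated convergence.

Part (c) follows from Prop.~\ref{prop:spacing}. For the converse, \eqref{virial} bounds $\sum k^2\gamma n_k$, which gives compactness in $\ell^1$.
\end{proof}

\section{The evolution of a condensate}\label{sec:6}

Let $u\in H^1(\T)$ with $\|u\|^2=M$, and let $I=I(u)$. Write $u(t)=R_{t\omega(I)}u$ for the solution of \eqref{nls}, and $\Phi(t)=\e^{-\ii tH}\Phi_u$. By Cor.~\ref{cor:conc}, $\Phi(t_N)$ is concentrated at $I$ for \emph{any} sequence of times $t_N$, with the same $P$. So every limit measure lives on $\ca T_I$, and it remains to find its Fourier coefficients.

We regard $n$ as a random variable with law $|\inner{\Psi_n}{\Phi_u}|^2$ and write $\mathbf E$ for expectations. Put $\Omega_l(n)=0$ if $n-l$ has a negative entry, and define
\[ \varphi_l(t)=\mathbf E\,\e^{-\ii t\Omega_l(n)}. \]

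\subsection{Reduction to the level spacings}

\begin{lem}\label{lem:fourier}
Let $t_N\in\R$ be arbitrary. If $\Phi(t_N)$ has limit measure $\mu$, then $\chi_l(u)\varphi_l(t_N)\to\int\chi_l\dd\mu$ for all $l\in\Lambda$.
\end{lem}

\begin{proof}
Given $\eta>0$, choose $b\in\ca W$ with $|b-\chi_l|\le\eta$ on $\ca T_I$, and put
\[ V=\int_\Theta\e^{\ii l\cdot\theta}U_\theta^*\hat bU_\theta\dd\theta. \]
By \eqref{egorov} with $c=\e^{-\ii l\cdot\theta}b$ and Fatou's lemma, $\limsup\|P(V-\hat b)P\|\le4\eta$. The operator $V$ maps each $\Psi_n$ to a multiple of $\Psi_{n-l}$. So we have the exact identity
\[ \e^{\ii tH}V\e^{-\ii tH}=V\e^{-\ii t\Omega_l(\hat n)}\qquad\text{for all }t\in\R. \]
Let $\approx$ denote equality up to $4\eta+o(1)$. With $t=t_N$,
\[ \int\chi_l\dd\mu\approx\inner{\Phi(t)}{\hat b\Phi(t)}\approx\inner{\Phi_u}{V\e^{-\ii t\Omega_l(\hat n)}\Phi_u}\approx\inner{\hat b^*\Phi_u}{\e^{-\ii t\Omega_l(\hat n)}\Phi_u}\approx\chi_l(u)\varphi_l(t). \]
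The last step uses Lemma~\ref{lem:wick}(ii). Now let $\eta\to0$.
\end{proof}

The functions $v\mapsto\omega_k(I(v))$ are smooth near $u$ in $\h$, and we denote them by $\omega_k$ too. Let $\zeta=(\zeta_k)_{k\in\Z}$ be the centred real Gaussian sequence with covariance
\begin{equation}\label{cov} \mathbf E\,\zeta_j\zeta_k=\re\inner{\nabla^\perp\omega_j(u)}{\nabla^\perp\omega_k(u)}. \end{equation}

\begin{lem}\label{lem:clt}
For $l\in\Lambda$, the variable $\gamma^{-1/2}(\Omega_l(n)-l\cdot\omega(I))$ converges in law to $l\cdot\zeta$. If $l\ne0$, then $l\cdot\zeta$ has positive variance.
\end{lem}

\begin{proof}
The event $n\in\ca N$ has probability tending to one. Let $\iota_k(n)$ be the eigenvalue of $\hat\iota_k$ on $\Psi_n$. On this event Lemma~\ref{lem:bs} gives
\[ \gamma n_k-I_k=\iota_k(n)-\iota_k(u)+O\Bigl(\gamma+\int_{\partial\D_k}|\tau_n-\Delta_I|^2\,|\mathrm d\lambda|\Bigr). \]
By Lemma~\ref{lem:wick}(ii) the error has expectation $O(\gamma)$, uniformly in $k$. Since $I_k=|z_k|^2$, we have $\|\nabla\iota_k(u)\|=\|\nabla I_k(u)\|\le C\sqrt{I_k}$. The same lemma then gives
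\[ \mathbf E\,1_{\ca N}|\gamma n_k-I_k|\le C\sqrt{\gamma I_k}+C\gamma. \]
We use this for $|k|\le\gamma^{-1/3}$. For larger $|k|$ we use $\sum k^2I_k<\infty$ and the bound
\[ \mathbf E\sum_k(2\pi k)^2\gamma n_k\le\gamma\,\mathbf E\,E(n)\le\int(|u'|^2+|u|^4), \]
which follows from \eqref{virial}. Altogether,
\begin{equation}\label{tight} \gamma^{-1/2}\,\mathbf E\,1_{\ca N}\sum_{|k|\ge K}|\gamma n_k-I_k|\le C\sum_{|k|\ge K}\sqrt{I_k}+C\gamma^{1/6}\qquad(K\ge0). \end{equation}
The series $\sum\sqrt{I_k}$ converges because $u\in H^1$.

Let $a_k=\partial_k(l\cdot\omega)(I)$, which is a bounded sequence. By Prop.~\ref{prop:spacing},
\[ \Omega_l(n)-l\cdot\omega(I)=\sum_ka_k(\gamma n_k-I_k)+O(\gamma+\|\gamma n-I\|_1^2). \]
By \eqref{tight} with $K=0$, the error is $o(\sqrt\gamma)$ in probability. Apply Lemma~\ref{lem:wick}(iii) to $\sum_{|k|<K}a_k\iota_k$, and let $K\to\infty$ using \eqref{tight}. The limit law is Gaussian with variance $\|\sum_ka_k\nabla^\perp I_k(u)\|^2=\|\nabla^\perp(l\cdot\omega)(u)\|^2$, as claimed.

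Suppose this variance is zero. Then $\sum_ka_k\nabla I_k(u)=cu=c\sum_k\nabla I_k(u)$, where $c$ is real by phase invariance. Varying $|z_k|$ shows that $a_k=c$ for all $k\in S$. Hence $l\cdot a=c\sum l_k=0$. But $l\cdot a$ is the Hessian of $h$ in the direction $l$, which is negative for $l\ne0$ by Prop.~\ref{prop:hess}.
\end{proof}

\subsection{The three time regimes}

\begin{thm}[Long-time classical limit]\label{thm:dyn}
Let $u\in H^1(\T)$ with $\|u\|^2=M$, let $I=I(u)$ and let $r\ge1$. Write $\|\cdot\|_{\rm tr}$ for the trace norm.
\begin{itemize}
\item[(a)] If $L_N=o(\sqrt N)$, then
\[ \sup_{|t|\le L_N}\bigl\|\Gamma^{(r)}[\Phi(t)]-\Gamma^{(r)}[u(t)]\bigr\|_{\rm tr}\to0. \]
\item[(b)] If $L_N=O(\sqrt N)$, then, with $\zeta$ as in \eqref{cov},
\[ \sup_{|t|\le L_N}\bigl\|\Gamma^{(r)}[\Phi(t)]-\mathbf E\,\Gamma^{(r)}[R_{t\sqrt\gamma\,\zeta}\,u(t)]\bigr\|_{\rm tr}\to0. \]
\item[(c)] If $L_N/\sqrt N\to\infty$, at any rate, then
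\[ \frac1{L_N}\int_0^{L_N}\bigl\|\Gamma^{(r)}[\Phi(t)]-\Gamma^{(r)}[\mu_I]\bigr\|_{\rm tr}\dd t\to0. \]
\end{itemize}
The range in (a) is sharp. If at least two gaps are open and $t_N/\sqrt N$ has a finite nonzero limit, the largest eigenvalue of $\Gamma^{(1)}[\Phi(t_N)]$ has upper limit less than $1$. If only one gap is open, (a) holds with $L_N=\infty$.
\end{thm}

\begin{proof}
For (a) and (b), take any $t_N$ with $|t_N|\le L_N$. Pass to a subsequence along which $t_N\sqrt\gamma\to s$, $t_N\omega(I)\to\theta$ in $\Theta$, and $\Phi(t_N)$ has a limit measure $\mu$. By Lemmas~\ref{lem:fourier} and \ref{lem:clt},
\begin{equation}\label{gauss} \int\chi_l\dd\mu=\chi_l(u)\,\e^{-\ii l\cdot\theta}\,\mathbf E\,\e^{-\ii s\,l\cdot\zeta}=\mathbf E\,\chi_l(R_{\theta+s\zeta}u)\qquad(l\in\Lambda). \end{equation}
Hence $\Gamma^{(r)}[\Phi(t_N)]\to\mathbf E\,\Gamma^{(r)}[R_{\theta+s\zeta}u]$ in trace norm. The comparison term in (b) has the same limit, by dominated convergence. So does the one in (a), where $s=0$.

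For (c), let $l\in\Lambda\setminus\{0\}$ and let $n'$ be an independent copy of $n$. Then
\[ \frac1{L_N}\int_0^{L_N}|\varphi_l(t)|^2\dd t\le\mathbf E\min\Bigl(1,\frac2{L_N|\Omega_l(n)-\Omega_l(n')|}\Bigr). \]
This tends to zero, because $L_N\sqrt\gamma\to\infty$ and $\gamma^{-1/2}(\Omega_l(n)-\Omega_l(n'))$ has a non-degenerate Gaussian limit. Enumerate $\Lambda\setminus\{0\}$ as $l^1,l^2,\dots$. Then the time average of $W(t)=\sum_j2^{-j}|\varphi_{l^j}(t)|^2$ tends to zero.

Suppose (c) fails. Then along a subsequence the trace distance exceeds some $c>0$ on a fixed fraction of $[0,L_N]$. Among those times we can choose $t_N$ with $W(t_N)\to0$. By Lemma~\ref{lem:fourier}, every limit measure of $\Phi(t_N)$ equals $\mu_I$, a contradiction.

If two gaps are open, there is a nonzero $l\in\Lambda$, and for $s\ne0$ the modulus of \eqref{gauss} is less than $1$. So $\mu$ is not carried by one circle of phases, and $\Gamma^{(1)}[\mu]$ has rank greater than one. If only one gap is open, $\ca T_I$ is a single circle of phases and every limit measure equals $\mu_I$.
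\end{proof}

\section{Summary and conclusions}\label{sec:7}

The QISM solution of the QNLS model converges to the classical inverse scattering solution. The transfer matrix becomes the discriminant, the Bethe roots fill the spectral gaps, the quantum numbers generate the torus action, and the Bethe states become the Haar measures on the tori. With an $O(\gamma)$ estimate for the level spacings, this determines the fate of every condensate of finite energy. In the sense of Thm.~\ref{thm:dyn}(c), it relaxes to the same state as the Bethe eigenvectors with $\gamma n\approx I(u)$.

The following questions are not settled here.
\begin{enumerate}
\item The main theorems give no rates of convergence, and Thm.~\ref{thm:bethe}(b) does not identify the phases of the form factors.
\item Thm.~\ref{thm:dyn}(c) concerns most times. For fixed $N$ the evolution is almost periodic, so exceptional times exist. We expect none in the window $\sqrt N\ll t\ll N$. By Lemma~\ref{lem:fourier}, a local limit theorem for $\Omega_l(n)$ would be the natural route to this.
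\item For attractive coupling the Bethe roots are complex and the Zakharov--Shabat operator is not self-adjoint. The arguments of Sect.~\ref{sec:4} do not apply in that case.
\end{enumerate}

\appendix

\section{Explicit formulae for one open gap}\label{app:A}

For $u=\sqrt M\e^{2\pi\ii kx}$ the Zakharov--Shabat system is gauge equivalent to one with constant coefficients. With $y=\lambda-2\pi k$,
\[ p=\pi k+\tfrac12\sqrt{y^2-4M},\qquad\rho=\tfrac1{2\pi}\sqrt{4M-y^2}\quad(|y|\le2\sqrt M). \]
Thus $I_k=M$, $h=(2\pi k)^2M+M^2$ and $\omega_k=(2\pi k)^2+2M$, in agreement with \eqref{nls}. The corresponding Bethe state has $n_k=N$, and for $k=0$ Prop.~\ref{prop:roots} gives Gaudin's semicircle law \cite{Ga}. In formula \eqref{hess} below, with $l_k=1$, we have $\xi_k=1$, $w_k=8M$ and $\ddot\Delta^2/(\Delta^2-4)=1/(16M)$ at $\nu_k$. The right-hand side is $4-2=2$, as it should be.

\section{Commutators of the transfer matrix with monomials}\label{app:B}

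\begin{lem}\label{lem:tail}
Let $B$ be a monomial.
\begin{itemize}
\item[(i)] In any horizontal strip, $\|[T(\lambda),B]\|\le C\gamma/(1+|\lambda|)$.
\item[(ii)] For large $K$ and finitely supported $\theta$ with $|\theta_k|\le\pi$, we have $\|\sum_{|k|>K}\theta_k[\hat\iota_k,B]\|\le C\gamma K^{-1/2}$, with $C$ independent of $K$, $\theta$ and $N$.
\end{itemize}
\end{lem}

\begin{proof}
By the Leibniz rule we may take $B=\gamma\sum_jo_j$ with $o=|\e^{2\pi\ii mx}\rangle\langle\e^{2\pi\ii m'x}|$. Then $[T(\lambda),B]$ is $\gamma$ times the operator whose symbol has kernels $[\Delta_r(\lambda),o_1+\dots+o_r]$. For bounded $\lambda$ this proves (i), so let $|\lambda|$ be large.

Composing \eqref{kernel} with $o_j$, on either side, amounts to integrating one of the $2r$ variables against an exponential. The limits of integration are its two neighbours in the chain defining $\Sigma_r^\pm$, with $\pm\frac12$ at the ends of the chain. So the kernel of the commutator is a sum of $8r$ terms of the form
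\begin{equation}\label{term} \frac{\e^{\mp\ii\lambda/2}\,\e^{\ii\lambda s}}{\lambda-2\pi m''}\;1_\Sigma\,\vartheta,\qquad m''\in\{m,m'\}. \end{equation}
Here $\Sigma$ is an ordered simplex in the other $2r-1$ variables, and $\vartheta$ is unimodular and independent of $\lambda$. The function $s$ is $\sum(x_j-y_j)$ with the integrated variable replaced by a neighbour. The numerator in \eqref{term} has modulus at most $\e^{|\im\lambda|/2}$. So each term has Hilbert--Schmidt norm at most $C|\lambda|^{-1}/\sqrt{(2r-1)!}$, and (i) follows.

For (ii), replace $\sin p_I$ by $\sin(\lambda/2)$ in the definition of $\iota_k$. For large $|k|$ this changes the weight by $O(\sup_{\partial\D_k}|G_I|)$, which is square summable by \eqref{ext}. By (i) and the Cauchy--Schwarz inequality, the total error is $O(\gamma K^{-1/2})$. By the residue theorem, $\hat\iota_k$ has now become $(-1)^kT(2\pi k)$.

The operator $(-1)^k\Delta_1(2\pi k)$ is the projection onto $\e^{2\pi\ii kx}$, so it commutes with $o$ for large $|k|$. For $r\ge2$, multiply \eqref{term} at $\lambda=2\pi k$ by $(-1)^k\theta_k$ and sum over $|k|>K$. The result is $g(s)1_\Sigma\vartheta$, where
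\[ g(s)=\sum_{|k|>K}\frac{\theta_k\e^{2\pi\ii ks}}{2\pi(k-m'')},\qquad\|g\|_{L^2(\T)}\le CK^{-1/2}. \]
Since $r\ge2$, some variable occurs in $s$ with coefficient $\pm1$. Integrating over that variable first bounds the Hilbert--Schmidt norm by $CK^{-1/2}/\sqrt{(2r-2)!}$. Summing over $r$ proves (ii).
\end{proof}

\section{Non-degeneracy of the frequencies}\label{app:C}

For the KdV equation, non-degeneracy of the finite-gap frequencies and concavity of the Hamiltonian in the actions are studied in \cite{BK,KK,KMMT}. We need a strict inequality on every NLS torus. We obtain it from a residue calculus with the quasi-momentum and the quasi-energy, a method standard in finite-gap theory.

\begin{prop}\label{prop:hess}
For $l\in\Lambda\setminus\{0\}$ we have $\sum_{j,k}l_jl_k\,\partial_j\omega_k(I)<0$.
\end{prop}

\begin{proof}
Let $J$ be the truncation of $I$ to $|k|\le K$, with $K$ large. In Steps 1--3 the gaps and the functions $p,G,\Delta$ are those of $J$, and indices run over its finitely many open gaps. We write $\delta$ for the derivative along $J+sl$ at $s=0$, which exists by \eqref{GJ}. Differentiating $\Delta=2\cos p$ gives
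\begin{equation}\label{var} \delta G=\frac{\delta\Delta}{2\sin p},\qquad\delta^2G=\frac{\delta^2\Delta}{2\sin p}+(\delta G)^2\cot p, \end{equation}
where $\delta\Delta$ and $\delta^2\Delta$ are entire.

\emph{Step 1: the first variation.} Off the open gaps, $\delta G$ is holomorphic and $\dot p=-\dot\Delta/(2\sin p)$ has no zeros. So $\delta G/\dot p=-\delta\Delta/\dot\Delta$ has at most simple poles at the $\nu_j$, and it vanishes at infinity. Thus
\[ \delta G=\sum_j\frac{2\xi_j\,\dot p}{\lambda-\nu_j},\qquad\delta\Delta(\nu_j)=-2\xi_j\ddot\Delta(\nu_j), \]
with real $\xi_j$. Applying $\oint_k$ gives $l=A\xi$, where $A_{kj}=\oint_k2\dot p/(\lambda-\nu_j)$. The residue at infinity and an integration by parts give
\begin{equation}\label{Mmatrix} \sum_kA_{kj}=1,\qquad A_{kj}=-2\int_{g_k}\frac{\rho_J(\lambda)\dd\lambda}{(\lambda-\nu_j)^2}<0\quad(j\ne k). \end{equation}
So $A$ is strictly diagonally dominant, and $A^{-1}$ has nonnegative entries and column sums $1$. In particular $\|\xi\|_1\le\|l\|_1$. Put $w=8A^{-1}J$. Then $w_k\ge8J_k/A_{kk}$ and $\sum w_k=8\sum J_k$.

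\emph{Step 2: the quasi-energy.} Let $v=4\lambda-\sum_jw_j/(\lambda-\nu_j)$. The function $v\dot p$ is holomorphic off the open gaps, and
\[ \oint_kv\dot p=4J_k-\tfrac12(Aw)_k=0,\qquad v\dot p=2\lambda+O(\lambda^{-2})\quad(\lambda\to\infty). \]
So it has a single-valued primitive $\Xi=\lambda^2+O(\lambda^{-1})$. The two boundary values of $v\dot p$ on $g_k$ are opposite. Hence there is a constant $\Xi_k$ such that $(\Xi-\Xi_k)/\sin p$ is holomorphic in $\D_k$. At the endpoints $\lambda_k^\pm$, the function $(\Xi-\Xi_k)\cot p$ takes the values $\dot\Xi/\dot p=v(\lambda_k^\pm)$.

\emph{Step 3: the second variation.} We have $\oint_k\delta^2G=0$. So \eqref{energy} and \eqref{var} give
\[ \delta^2h=\sum_k\oint_k\lambda^2\delta^2G=\sum_k\oint_k(\Xi-\Xi_k)\,\delta^2G=\sum_k\oint_k(\Xi-\Xi_k)(\delta G)^2\cot p. \]
In $\D_k$ the function $(\delta G)^2=(\delta\Delta)^2/(4-\Delta^2)$ has at most simple poles at $\lambda_k^\pm$. Hence $\delta^2h$ is the sum of the residues of $v(\delta G)^2$ at all the $\lambda_k^\pm$. The only other poles of $v(\delta G)^2$ are the $\nu_k$, and at infinity it equals $4(\sum l_k)^2/\lambda+O(\lambda^{-2})$. Therefore
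\begin{equation}\label{hess} \delta^2h=4\Bigl(\sum_kl_k\Bigr)^2-\sum_k\frac{4w_k\,\xi_k^2\,\ddot\Delta(\nu_k)^2}{\Delta(\nu_k)^2-4}. \end{equation}
For $l\in\Lambda$ the first term vanishes. So for every open gap $j$,
\begin{equation}\label{hessbound} \delta^2h\le-\frac{32J_j\,\xi_j^2\,\ddot\Delta(\nu_j)^2}{A_{jj}\,(\Delta(\nu_j)^2-4)}. \end{equation}

\emph{Step 4: the limit $K\to\infty$.} The left side of \eqref{hessbound} tends to the Hessian at $I$, since $\mathfrak E\circ\mathbf G$ is analytic on a ball in $\ell^1$. The quantities $\Delta$, $\nu_j$ and $A_{kj}$ converge to those of $I$. Along a subsequence $\xi$ converges termwise to some $\xi^\infty\in\ell^1(S)$. By \eqref{Mmatrix}, $|A_{kj}|\le C|k-j|^{-2}$ for $j\ne k$, uniformly in $K$. So $l=A\xi$ passes to the limit, and $\xi_j^\infty\ne0$ for some $j\in S$. For this $j$ the right side of \eqref{hessbound} has a negative limit, because $\nu_j$ is a simple zero of $\dot\Delta_I$.
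\end{proof}

\end{document}
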